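\documentclass[12pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\bA}{\breve{\mathbb A}}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbb G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
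\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathfrak d}
\newcommand{\hg}{\widehat{\mathfrak g}}
\newcommand{\sV}{\mathsf V}
\newcommand{\sn}{\mathsf n}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Hk}{Hk}

\title{The Ramanujan conjecture over function fields at every place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a global function field. We prove that a unitary cuspidal automorphic representation of $G$ with one monomial geometric supercuspidal component is tempered at every place. This removes from a theorem of Sawin and Templier the base change hypothesis and the restrictions on the group, the characteristic and the place. We obtain the same conclusion under three other conditions at a single place. In particular, the generalized Ramanujan conjecture holds for the globally generic cuspidal representations of every quasi-split group.
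\end{abstract}

\maketitle
\tableofcontents

\section{Main result}

Throughout, $X$ is a smooth projective geometrically connected curve over $k=\F_q$, of any characteristic, $F$ is its function field, and $G$ is a connected reductive group over $F$. L.~Lafforgue~\cite{LL} showed that all local components of a unitary cuspidal representation of $\mathrm{GL}(r)$ are tempered. This fails for other groups, already for $\mathrm{Sp}_4$, and one looks for a condition at a single place that restores it.

Sawin and Templier~\cite[Thm.~1.1]{ST} proposed the condition that one component be \emph{monomial geometric supercuspidal} (mgs, see Definition~\ref{d:mgs}). They proved temperedness at the unramified places under three further assumptions: $G$ is split semisimple, the characteristic is odd, and the representation has a suitable base change to every constant field extension (their Condition BC). We show that the local condition alone suffices, and that it controls the ramified places too.

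\begin{theorem}\label{t:main}
Let $\pi$ be a cuspidal automorphic representation of $G(\A_F)$ with unitary central character. Suppose that one of the following holds at some place $u$:
\begin{enumerate}[\rm(a)]
\item $\pi_u$ is mgs;
\item $G$ is split at $u$, and $\pi_u$ is unramified and generic;
\item $G$ is quasi-split at $u$, and $\pi_u$ is a character twist of the Steinberg representation;
\item $\pi_u$ is unramified and tempered.
\end{enumerate}
Then $\pi_v$ is tempered at every place $v$ of $F$.
\end{theorem}

A globally generic representation satisfies (b) at infinitely many places. We thus obtain the generalized Ramanujan conjecture over function fields.

\begin{corollary}\label{c:generic}
If $G$ is quasi-split, every globally generic cuspidal automorphic representation of $G(\A_F)$ with unitary central character is tempered at every place.
\end{corollary}

\subsection{Earlier work}
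At unramified places, Ciubotaru and Harris~\cite{CH} deduced temperedness from one generic unramified component together with one tempered component. OpenAI~\cite{OA1} recently established, for split semisimple groups and arbitrary level, the Ramanujan--Arthur decomposition that Gaitsgory, V.~Lafforgue and Raskin~\cite{GLR} had conjectured at level one. For split adjoint simple groups they deduced that (b) implies temperedness at the unramified places. Under (d), temperedness at the unramified places follows from V.~Lafforgue's parameters~\cite{VL}, see~\cite[Thm.~11.7]{ST}. Under (c) it was conjectured by Clozel~\cite{Clo}. Under (a) it follows whenever the local parameter of $\pi_u$ is known to be irreducible~\cite[\S11]{ST}; for the parameters of Yu's supercuspidals, see Cotner and Feng~\cite{CF}.

At ramified places, Corollary~\ref{c:generic} was proved by Lomel\'i for split classical and unitary groups~\cite{Lom1,Lom2}, and by OpenAI for split adjoint exceptional groups~\cite{OA2}. These results require genericity. Theorem~\ref{t:main} treats the ramified places without it, and applies to non-split groups.

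\subsection{Outline of the proof}
In cases (a) and (b) we first prove temperedness at one place $x$ where $G$ splits. As in~\cite{ST}, we bound Hecke operators over $F_n=F\otimes\F_{q^n}$ by geometry and let $n$ grow. We use the Iwahori operators $\theta_\lambda$. For these, base change can be replaced by an identity between the Galois-twisted trace of $\theta_\lambda$ over $F_n$ and the trace of $\theta_\lambda^n$ over $F$ (Section~\ref{s:trace}). It is then enough to bound the former by $C_\lambda q^{cn}$ with $c$ independent of $\lambda$.

Section~\ref{s:kernels} proves such bounds. In case (a), Artin vanishing and Verdier duality suffice, and we do not need the compactification that restricts the group and the characteristic in~\cite{ST}. In case (b) we multiply $\theta_\lambda$ by a central element that vanishes on non-generic parameters. The product factors through Whittaker averaging, which the geometric Casselman--Shalika formula controls. Section~\ref{s:split} draws the spectral consequences.

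In all four cases the global parameter of $\pi$ is pure (Section~\ref{s:parameters}). Section~\ref{s:ramified} shows that purity implies temperedness at any place $v$. The Jacquet modules at $v$ of the cohomology of shtukas have a filtration stable under the local Weil group. If $\pi_v$ had a non-tempered exponent, Deligne's weight-monodromy theorem would force the monodromy operator to violate this filtration.

Several of these ideas have antecedents. The trace identity descends from the base change arguments of Kottwitz~\cite{Kot}, Labesse~\cite{Lab} and~\cite[\S4]{ST}, and from Flicker's regular test functions~\cite{Fli}. For split groups, \cite{OA1} proves a closely related ``rotation'' identity, also by Lang's theorem on a Picard group. That paper likewise treats the continuous spectrum by a polynomial filter and induction, and isolates an extremal weight as we do in \S\ref{sub:monodromy}. We do not use its results. The link between Whittaker averaging and exactness of Hecke functors appears in~\cite{FR}, and the filtration of Section~\ref{s:ramified} goes back to~\cite{BG}.

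\begin{remark}
We prove neither Condition BC nor the conjecture~\cite[Conj.~11.2]{ST} on the parameters of mgs representations; the argument avoids both. Section~\ref{s:ramified} relies on the recent preprint~\cite{LH2}. The results at unramified places are independent of that section.
\end{remark}

\section{Preliminaries}

\subsection{Levels and mgs representations}
Put $k_n=\F_{q^n}$, $F_n=F\otimes_k k_n$ and $L=F\otimes_k\bar k$. Let $\bA$ be the ad\`ele ring of $L$ and $\varphi$ the arithmetic Frobenius. The fixed rings of $\varphi^n$ in $L$ and $\bA$ are $F_n$ and $\A_{F_n}$. For a place $v$ of $F$, let $L_v$ be the product of the completions $L_y$ at the points $y\in X(\bar k)$ above $v$, and let $t$ denote a uniformizer of $F_v$. We fix an isomorphism $\Ql\simeq\C$, with $\ell\nmid q$.

Take a parahoric model of $G$ over $\mathfrak o_v$, an integer $i\geq1$, and a smooth connected $k$-subgroup $H$ of the Weil restriction of this model from $\mathfrak o_v/t^i$ to $k$. The inverse image $K_v\subset G(L_v)$ of $H(\bar k)$ is a connected pro-algebraic group, which we call a \emph{level} at $v$. A character sheaf $\cL$ on $H$ is a multiplicative lisse sheaf of rank one. We recall three facts from~\cite[\S2.4]{ST}. The sheaf $\cL$ has finite order. Its trace function over $k_n$ is a character $\chi_n$ of $K_v^{\varphi^n}$ of the same order. There is a central extension $\widetilde K_v$ of $K_v$ by $\C^\times$, with an action of $\varphi$, such that
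\begin{equation}\label{e:chi}
\chi_n(g)=\varphi^n(\tilde g)\,\tilde g^{-1}\qquad\text{for any lift $\tilde g$ of $g$.}
\end{equation}

\begin{definition}\label{d:mgs}
The pair $(K_u,\cL)$ is \emph{geometrically supercuspidal} if, for every $y$ above $u$ and the unipotent radical $N$ of every proper parabolic subgroup of $G_{L_y}$, the pullback of $\cL$ to the identity component of $K_u\cap N(L_y)$ is nontrivial. An irreducible representation of $G(F_u)$ is \emph{mgs} if, for some such pair, it has a nonzero vector on which $K_u^\varphi$ acts by $\chi_1$.
\end{definition}

This includes the mgs representations of~\cite[\S3]{ST}, for which the model is reductive.

\subsection{Reduction to simply connected groups}

\begin{lemma}\label{l:sc}
It suffices to prove Theorem~\ref{t:main} for $G$ semisimple and simply connected.
\end{lemma}

\begin{proof}
Let $j\colon G'\to G$ be the simply connected cover of the derived group. Each $\pi_v\circ j$ is a finite direct sum of irreducible representations, all conjugate under $G(F_v)$~\cite{Sil}. Pulling back cusp forms gives a cuspidal representation $\pi'$ of $G'$ such that every $\pi'_v$ is a summand of $\pi_v\circ j$. By Casselman's criterion~\cite[III.2]{Wal}, $\pi_v$ is tempered if and only if $\pi'_v$ is. Conditions (b), (c) and (d) pass to $\pi'$. For (a), pull $(K_u,\cL)$ back to $G'$, take the identity component, and conjugate by a suitable element of $G(F_u)$. The resulting pair is geometrically supercuspidal because $j$ is an isomorphism on unipotent radicals.
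\end{proof}

From now on $G$ is semisimple and simply connected.

\subsection{The Iwahori--Hecke algebra}
Let $x$ be a place at which $G$ splits, with residue field of order $q_x$. Fix a split maximal torus $T$ in a Borel subgroup over $F_x$, and a compatible Iwahori subgroup $I$. Write $\Lambda=X_*(T)=X^*(\widehat T)$, $W$ for the Weyl group, and $\rho$ for the half-sum of the positive roots.

Let $\cH_Q$ be the Iwahori--Hecke algebra over the unramified extension of $F_x$ with residue field of order $Q$. It is a specialization of a generic algebra, in which $Q$ is an indeterminate. It contains $\C[\Lambda]$, with basis $\theta_\lambda$, where $\theta_\lambda=Q^{-\langle\rho,\lambda\rangle}1_{I\lambda(t)I}$ for dominant $\lambda$. Its center is $\cZ=\C[\Lambda]^W$. If $z\in\cZ$ and $e$ is the idempotent of a hyperspecial subgroup containing $I$, then $ze$ has Satake transform $z$~\cite{Lus}. The \emph{exponents} of a finite-dimensional module are the joint eigenvalues $s\in\widehat T(\C)$ of the $\theta_\lambda$. For the module of $I$-fixed vectors in a representation, they are the unramified exponents of its normalized Jacquet module. Put
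\[
\dd=\prod_\alpha(1-Q^{-1}\theta_\alpha)\in\cZ ,
\]
the product being over all coroots. This element is self-adjoint. The Satake parameter $s$ of a generic unramified representation satisfies $\dd(s)\neq0$~\cite{Li}.

\begin{lemma}\label{l:hecke}
\begin{enumerate}[\rm(i)]
\item If $\dd$ is invertible on a finite-dimensional module, its set of exponents is $W$-stable.
\item For some $r_0\geq1$ there is an identity $\dd^{2r_0-1}=\sum_j f_je_jf_j'$ in the generic algebra over $\mathbb Q(Q^{1/2})$, where the $e_j$ are idempotents of hyperspecial subgroups containing $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The intertwining element of a simple reflection $s_\alpha$ carries $\theta_\lambda$ to $\theta_{s_\alpha\lambda}$. Its square is a nonzero multiple of $(1-Q^{-1}\theta_\alpha)(1-Q^{-1}\theta_{-\alpha})$. This gives (i).

For (ii), take $Q\in\C$ transcendental, and let $\cH'=\bigoplus_\omega\cH_Q\,\omega$ be the algebra of the adjoint group, where $\omega$ runs over the elements of length zero. By Kato's criterion~\cite{Kato}, a principal series of $\cH'$ with $\dd(s)\ne0$ is irreducible. So a hyperspecial idempotent $e$ acts nontrivially on every simple module with $\dd(s)\neq0$. Since $\cH'$ is finite over its center, the Nullstellensatz shows that all large powers of $\dd$ lie in $\cH'e\cH'$. The identity descends to $\mathbb Q(Q^{1/2})$ by linear algebra. Its component in $\cH_Q$ has the required form, with $e_j=\omega_je\omega_j^{-1}$.
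\end{proof}

\section{Geometric setup}\label{s:setup}

This section collects the reduction theory that we need, uniformly in the constant field. Lemmas~\ref{l:siegel} and~\ref{l:cusp} adapt arguments of~\cite[\S\S7.3, 8.2]{ST} to non-split groups.

Fix a product of levels $K=\prod_vK_v$, coming from a reductive model of $G$ at almost all places, with $K_x$ the Iwahori level. We take $K_v$ pro-unipotent at one auxiliary place. We consider two cases. In the \emph{mgs case}, a geometrically supercuspidal pair $(K_u,\cL)$ is given at a place $u\neq x$. In the \emph{untwisted case}, $\cL$ and the $\chi_n$ are trivial. The letter $c$ denotes constants that depend only on these fixed data. The letter $C$ denotes constants that may also depend on a cocharacter $\lambda$ or a height bound $R$, but never on $n$.

Let $\Bun_K$ be the stack of torsors with $K$-level structure. It is smooth and locally of finite type, with affine diagonal~\cite{Hei}. The vanishing of $H^1(L,G)$ and of $H^1(F_n,G)$~\cite{Har2}, together with Lang's theorem, gives equivalences of groupoids
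\[
\Bun_K(\bar k)=G(L)\backslash G(\bA)/K,\qquad
\Bun_K(k_n)=G(F_n)\backslash G(\A_{F_n})/K^{\varphi^n}.
\]
The automorphism groups $\Aut(g)=G(L)\cap gKg^{-1}$ are unipotent, because of the auxiliary place.

Fix an embedding $G\subset\mathrm{SL}(V)$ over $F$, with $V$ containing the adjoint representation, and an adelic lattice in $V\otimes\bA$ stable under $K$ and $\varphi$. Its translate by $g\in G(\bA)$ defines a vector bundle $\cV_g$ on $X_{\bar k}$ with generic fiber $V_L$. The \emph{height} $\hgt(g)$ is the largest degree of a subbundle of $\cV_g$. A subset of $G(\bA)$ is \emph{bounded} if the total degree of the poles of its matrix entries is bounded. Right multiplication by a bounded set changes the height by a bounded amount.

The group $G_L$ is quasi-split. Let $T_0N_0$ be a Borel subgroup over $L$ and $S$ the maximal split subtorus of $T_0$. Let $z$ be an id\`ele which is the inverse of a uniformizer at one point $y_0$, not above $u$, and is $1$ elsewhere.

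\begin{lemma}\label{l:siegel}
There is a bounded set $\Omega$ such that $G(\bA)$ is the union of the sets $G(L)\mu(z)\Omega$ over the dominant cocharacters $\mu$ of $S$.
\end{lemma}

\begin{proof}
Fix an Iwasawa decomposition, and let $t_0(g)$ be the torus component of $g$. Define $\mathsf H(g)\in X_*(S)\otimes\mathbb R$ by $\langle\xi,\mathsf H(g)\rangle=-\deg\xi(t_0(g))$ for the $L$-rational characters $\xi$. As $\gamma$ runs over $G(L)$, the integer $\langle2\rho,\mathsf H(\gamma g)\rangle$ is, up to a bounded error, the degree of a line subbundle of a fixed vector bundle. So we may assume that it is largest at $\gamma=1$.

We claim that then $\langle\alpha,\mathsf H(g)\rangle\geq-c$ for each simple relative root $\alpha$. Left multiplication by an $L$-point of the corresponding rank one Levi subgroup changes $\mathsf H$ by a multiple of $\alpha^\vee$. It therefore suffices to show that the inequality can be achieved in this way. That is a statement about the adjoint group of the Levi, which is a Weil restriction of $\mathrm{PGL}_2$ or $\mathrm{PU}_3$ from a curve $X'$. For $\mathrm{PGL}_2$, a rank two bundle of degree $0$ or $1$ has a line subbundle of degree $\geq-c$ by Riemann--Roch. For $\mathrm{PU}_3$ we have a rank three bundle of bounded degree on a double cover of $X'$, with a hermitian form whose poles are bounded, and we need an isotropic line subbundle of degree $\geq-c$. After twisting by a divisor of degree $d$ on $X'$, there are at least $6d-c$ independent sections. Isotropy imposes at most $2d+c$ homogeneous quadratic equations over $\bar k$. So there is a nonzero solution for a bounded $d$, which proves the claim.

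The torus $T_0$ is a product of Weil restrictions of $\G_m$. By the claim and Riemann--Roch, $t_0(g)$ lies in $T_0(L)\mu(z)$ times a bounded set, with $\mu$ dominant. Finally $N_0(\bA)=N_0(L)\Omega_0$ with $\Omega_0$ bounded, and $\mu(z)^{-1}\Omega_0\mu(z)$ is bounded uniformly for dominant $\mu$.
\end{proof}

\begin{lemma}\label{l:count}
The locus $\hgt\leq R$ in $\Bun_K$ is open and quasi-compact. It has at most $Cq^{cn}$ isomorphism classes of $k_n$-points, with $c$ independent of $R$. The number of its $k$-points is bounded by a polynomial in $R$.
\end{lemma}

\begin{proof}
Openness is semicontinuity. The image of $\Omega$ in $G(\bA)/K$ is covered by finitely many strata of a Beilinson--Drinfeld Grassmannian, of dimension at most $c$, on which $\omega\mapsto\mu(z)\omega$ defines a morphism to $\Bun_K$. Since $\hgt(\mu(z)\omega)\geq|\mu|/c-c$, the locus is covered by the images of finitely many varieties of dimension at most $c$. It is therefore quasi-compact, and stratified by gerbes over varieties of dimension at most $c$. The number of classes above a $k_n$-point of such a variety is bounded by the order of a component group. This gives the second assertion. The third follows in the same way from reduction theory over $F$~\cite{Har1}, where $\Omega$ is compact.
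\end{proof}

\begin{lemma}\label{l:cusp}
In the mgs case there is $R_0$ such that the pullback of $\cL$ to the identity component of $\Aut(g)$ is nontrivial whenever $\hgt(g)>R_0$.
\end{lemma}

\begin{proof}
Write $g=\mu(z)\omega$. If the height is large, so is $\langle\alpha,\mu\rangle$ for some simple relative root $\alpha$. Let $N$ be the unipotent radical of the corresponding maximal parabolic subgroup, and $K'$ the kernel of $K\to H(\bar k)$. Choose coordinates on $N$ that are eigenfunctions for $S$ and make the group law triangular. Since $\omega$ is bounded, there is a divisor $D$ of bounded degree such that the adelic points whose coordinates vanish along $D$ form a subgroup of $\omega K'\omega^{-1}$. Let $\mathcal N\subset gK'g^{-1}$ be its conjugate by $\mu(z)$. It is an iterated extension of the adelic lattices of the line bundles $\cO(\langle\beta,\mu\rangle y_0-D)$, for $\beta$ a root of $N$. These have no $H^1$, since $\langle\beta,\mu\rangle\geq\langle\alpha,\mu\rangle$. Hence $N(\bA)=N(L)\mathcal N$, and $N(L)\cap\mathcal N$ is an affine space.

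Put $\mathcal N'=N(\bA)\cap gKg^{-1}$. The sheaf $\cL$ descends to $\mathcal N'/\mathcal N$, and is nontrivial on the component of the identity by Definition~\ref{d:mgs}. The subgroup $N(L)\cap\mathcal N'$ of $\Aut(g)$ acts transitively on $\mathcal N'/\mathcal N$ with connected stabilizer. So $\cL$ remains nontrivial on its identity component.
\end{proof}

\section{A substitute for base change}\label{s:trace}

We now compare a twisted trace over $F_n$ with a trace over $F$. We first show that both are finite sums, and then match their terms.

Let $m$ be $\deg x$ times the order of the automorphism group of the root system of $G$. From now on $n\equiv1\pmod m$. Then $x$ is inert in $F_n$, with residue field of order $Q=q_x^n$. Let $\cA_n$ be the space of square-integrable functions on $G(F_n)\backslash G(\A_{F_n})$ on which $K^{\varphi^n}$ acts by $\chi_n$. It carries commuting actions of $\cH_Q$ and $\varphi$. It has an orthonormal basis $(e_g)$ of functions supported at single points $g\in\Bun_K(k_n)$. For an operator $B$, put $\Tr(B\mid\cA_n)=\sum_g\langle Be_g,e_g\rangle$ when only finitely many terms are nonzero.

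Call $\lambda\in\Lambda$ \emph{very regular} if it is dominant and $\langle\xi,\lambda\rangle\neq0$ for every nonzero weight $\xi$ of $T$ on the exterior algebra $\bigwedge V$. Fix such a $\lambda$, and put $a=\lambda(t)\in G(F_x)\subset G(\bA)$. Unfolding gives
\begin{equation}\label{e:diag}
Q^{\langle\rho,\lambda\rangle}\langle\theta_\lambda\varphi e_g,e_g\rangle
=\frac1{|\Aut(g)(k_n)|}\sum_{\substack{\delta\in G(F_n)\\ g^{-1}\delta\varphi(g)\in KaK}}\chi_n\bigl((g^{-1}\delta\varphi(g))_u\bigr)^{-1}.
\end{equation}
The right side is zero at the points $g$ that support no function in $\cA_n$.

The group $G(L)\rtimes\varphi^\Z$ acts on $Y=G(\bA)/K$. We write $\inv(gK,g'K)=b$ if $g^{-1}g'\in KbK$.

\begin{lemma}\label{l:chain}
Let $\gamma\in G(L)$ and $y\in Y$ satisfy $\inv(y,\gamma y)=a^n$. Then the centralizer $T_\gamma$ of $\gamma$ is a maximal torus. Over $L_x$ it has a cocharacter $\nu$, conjugate to $\lambda$, determined by $n\langle\xi,\nu\rangle=\operatorname{val}\xi(\gamma)$ for all characters $\xi$. Put $a_\gamma=\nu(t)\in T_\gamma(\bA)$. The unique chain $y=y_0,\dots,y_n=\gamma y$ with all $\inv(y_i,y_{i+1})=a$ is $y_i=a_\gamma^iy$.
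\end{lemma}

\begin{proof}
Conjugation by $a$ contracts the positive part of the Iwahori factorization of $K_x$, and conjugation by $a^{-1}$ contracts the negative part. Two standard facts follow. The multiplication map from the $n$-fold contracted product of $K_xaK_x$ to $K_xa^nK_x$ is bijective. By successive approximation, every element of $K_xa^nK_x$ is $K_x$-conjugate into $a^n(T\cap K_x)$. So $y$ has a representative $g$ with $g_x^{-1}\gamma g_x\in a^n(T\cap K_x)$. This element has centralizer $T$, as $\lambda$ is regular. Take $\nu=g_x\lambda g_x^{-1}$.
\end{proof}

\begin{lemma}\label{l:support}
If the sum in \eqref{e:diag} is nonempty, then $\hgt(g)\leq c(1+|\lambda|)$.
\end{lemma}

\begin{proof}
The semilinear map $\Phi=\delta\varphi$ carries $\cV_g$ onto $\cV_{\Phi g}$, preserving degrees of subbundles. We have $\cV_{\Phi g}\subset\cV_g(D)$ for a divisor $D$ of degree at most $c|\lambda|$. If the height is large compared with $1+|\lambda|$, the Harder--Narasimhan filtration of $\cV_g$ has a step $\cW$ of large degree at which the slopes drop by more than $\deg D$. Then $\Phi\cW\to(\cV_g/\cW)(D)$ is zero. So $\Phi$ preserves the line $\det\cW_L\subset\bigwedge V_L$. So does $\varphi^n$, which fixes $g$.

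The element $\gamma=\Phi^n\varphi^{-n}$ satisfies the hypothesis of Lemma~\ref{l:chain} and commutes with $\Phi$. Its eigenvalue on this line thus lies in $F^\times$. It is a unit away from $x$, hence at $x$. Since $\lambda$ is very regular, a generator $w$ of the line is fixed by $T_\gamma$.

The orbit of a vector fixed by a maximal torus is closed. Indeed its orbit under a Borel subgroup containing the torus is the orbit of a unipotent group, and the flag variety is proper. So $f(w)\neq0$ for some $f$ in a fixed finite set of homogeneous invariants of positive degree. Such an $f$ gives a nonzero map $(\det\cW)^{\otimes\deg f}\to\cO(D_0)$, for a fixed divisor $D_0$. Hence $\deg\cW\leq c$, a contradiction.
\end{proof}

\begin{lemma}\label{l:lang}
In the situation of Lemma~\ref{l:chain}, suppose that $\gamma$ commutes with some $\Phi\in G(L)\varphi$. Conjugation by $\Phi$ on $T_\gamma$ is independent of $\Phi$; denote it by $\varphi$. Then
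\[
a_\gamma^m=b\,\varphi(z)z^{-1}\qquad\text{for some $b\in T_\gamma(L)$ and $z\in T_\gamma(\bA)$.}
\]
\end{lemma}

\begin{proof}
Two choices of $\Phi$ differ by an element of $T_\gamma(L)$, which gives the independence. The resulting action of the Weil group of $F$ on the characters of $T_\gamma$ preserves the roots. So $T_\gamma$ descends to $F$, with $\gamma\in T_\gamma(F)$, and the degree $d$ of its splitting field $F'$ divides $m$. The cocharacter $\nu$ is determined by $\gamma$, so it is defined over $F_x$. The decomposition group at $x$ acts through the Weyl group and fixes the regular element $\nu$. Hence $x$ splits completely in $F'$. We regard $\nu$ as defined over $F'$ by choosing a place $x'$ above $x$.

For an $F$-rational character $\xi$, the function $\xi(\gamma)$ is a unit away from $x$, so $\langle\xi,\nu\rangle=0$. Thus the Galois conjugates of $\nu$ sum to zero. The homomorphism $\psi=N_{F'/F}\circ\nu\colon\operatorname{Res}_{F'/F}\G_m\to T_\gamma$ is therefore trivial on $\G_m$. Since $a_\gamma=\psi(t_{x'})$, the element $a_\gamma^d$ is the image of the id\`ele $t_{x'}^d\prod_{x''\mid x}t_{x''}^{-1}$, which has degree zero.

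Every id\`ele of $F'$ of degree zero has the form $b\,\varphi(z)z^{-1}$, with $b\in(F'\otimes_k\bar k)^\times$ and $z$ an id\`ele of $F'\otimes_k\bar k$. Indeed $\varphi$ permutes transitively the geometric components of the curve of $F'$, and $\varphi-1$ is surjective on its Jacobian and on the unit id\`eles by Lang's theorem. Now apply $\psi$.
\end{proof}

\begin{proposition}\label{p:trace}
If $\lambda$ is very regular and $n\equiv1\pmod m$, then
\[
\Tr(\theta_\lambda\varphi\mid\cA_n)=\Tr(\theta_{n\lambda}\mid\cA_1).
\]
\end{proposition}

\begin{proof}
Both sums are finite by Lemma~\ref{l:support}, applied to $(n,\lambda)$ and to $(1,n\lambda)$. We omit their common factor $Q^{-\langle\rho,\lambda\rangle}$.

Suppose that commuting elements $\Phi,\Psi$ of $G(L)\rtimes\varphi^\Z$ fix the $u$-component of $y=gK$. Let $[\Phi,\Psi]_y\in\C^\times$ be the commutator of lifts of $g_u^{-1}\Phi g_u$ and $g_u^{-1}\Psi g_u$ to $\widetilde K_u\rtimes\varphi^\Z$. It is independent of $g$, bimultiplicative and alternating.

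A $k_n$-point of $\Bun_K$ is a pair $(y,\Psi)$ with $\Psi\in G(L)\varphi^n$ and $\Psi y=y$, modulo $G(L)$. By \eqref{e:chi} and \eqref{e:diag}, the left side counts such pairs together with an element $\Phi\in G(L)\varphi$ that commutes with $\Psi$ and satisfies $\inv(y,\Phi y)=a$. Each class has weight $[\Phi,\Psi]_y$, divided by the order of its automorphism group. Put $\gamma=\Phi^n\Psi^{-1}$. Then $\inv(y,\gamma y)=a^n$, and the weight is $[\gamma,\Phi]_y$. By Lemma~\ref{l:chain}, and because $\Phi$ commutes with $a_\gamma$, the conditions on $y$ amount to $\Phi y=a_\gamma y$.

For $j=0,1$, let $S_j(\gamma)$ be the set of $(\Phi,y)\in G(L)\varphi\times Y$ such that
\[
\Phi\gamma=\gamma\Phi,\qquad\inv(y,\gamma y)=a^n,\qquad\Phi y=a_\gamma^jy .
\]
We have shown that the left side is the sum, over the conjugacy classes $\gamma$ of $G(L)$, of the count of the groupoid $S_1(\gamma)/T_\gamma(L)$ with weight $[\gamma,\Phi]_y$. The right side is the same sum for $S_0(\gamma)$.

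Fix $\gamma$ for which one of the two sets is nonempty. Since $m$ divides $1-n$, Lemma~\ref{l:lang} gives $a_\gamma^{1-n}=b\,\varphi(z)z^{-1}$. Consider the invertible $T_\gamma(L)$-equivariant map
\[
(\Phi,y)\longmapsto(\gamma b\Phi,\,zy).
\]
It preserves the first two conditions. Under these conditions $\gamma$ acts on $y$ and on $\Phi y$ as $a_\gamma^n$, so
\[
\gamma b\Phi(zy)=a_\gamma^{1-n}z\gamma\,\Phi y=a_\gamma z\,\Phi y .
\]
Hence the map is a bijection $S_0(\gamma)\to S_1(\gamma)$. As $a_\gamma$ is trivial at $u$, we have $(zg)_u^{-1}\gamma b\Phi\,(zg)_u=g_u^{-1}\gamma\Phi g_u$. The new weight is therefore $[\gamma,\gamma\Phi]_y=[\gamma,\Phi]_y$.
\end{proof}

\section{Bounds for Hecke kernels}\label{s:kernels}

The matrix entries of Hecke operators over $F_n$ are exponential sums. We bound the top degree of the corresponding cohomology and apply Deligne's theorem on weights~\cite[3.3.1]{Del}.

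Let $1_R$ be multiplication by the indicator function of $\{\hgt\leq R\}$. A sequence of operators $B_n$ on $L^2(G(F_n)\backslash G(\A_{F_n}))$, defined for large $n$, has \emph{growth at most $c$} if for every $R$ we have $\|1_RB_n1_R\|\leq Cq^{cn}$. Operators on $\cA_n$ are extended by zero. By Lemma~\ref{l:count}, it suffices to bound the individual matrix entries, at the cost of a fixed increase in $c$. If we compose with convolution by functions supported in a fixed bounded set and of $L^1$-norm $O(q^{c'n})$, the growth increases by at most $c'$. This applies to any fixed element of the generic Hecke algebra.

\subsection{The mgs case}

\begin{proposition}\label{p:mgs}
In the mgs case there is $c$ such that $\theta_\lambda$ has growth at most $c$ for all dominant $\lambda$.
\end{proposition}

\begin{proof}
Let $Z=\{\delta\in G(L):g_1^{-1}\delta g_2\in K\lambda(t)K\}$ be the fiber of the Hecke correspondence over $(g_1,g_2)$, and put $d=\deg(x)\langle2\rho,\lambda\rangle$. The matrix entry at $(g_1,g_2)$ has absolute value at most
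\[
q^{-nd/2}\Bigl|\sum_{\delta\in Z(k_n)}\chi_n\bigl((g_1^{-1}\delta g_2)_u\bigr)\Bigr|.
\]
By constructibility, the Betti numbers of $(Z,\cL)$ are bounded when the heights are. So it suffices to show that $H^i_c(Z,\cL)=0$ for $i>d+c$. We work over $\bar k$.

Let $\widetilde H\to H$ be the connected cyclic covering defined by $\cL$. It is a central extension, with kernel $A$ say. With $K'$ the kernel of $K\to H(\bar k)$, the stack $\mathcal B=\Bun_{K'}/\widetilde H$ is an $A$-gerbe over $\Bun_K$. Let $D^\pm$ be the category of constructible complexes on $\mathcal B$ on which $A$ acts by the faithful character attached to $\cL^{\pm1}$. By Lemma~\ref{l:cusp}, at a point of height greater than $R_0$ the identity component of the automorphism group meets $A$ nontrivially. So every object of $D^\pm$ has zero stalks outside the quasi-compact open substack $U=\{\hgt\leq R_0\}$. Consequently Verdier duality $\mathbb D$, which exchanges $D^+$ and $D^-$, sends objects in ordinary degrees $\leq0$ to degrees $\geq-c$, and objects in degrees $\geq0$ to degrees $\leq c$.

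Let $\cP$ be a $K_x$-equivariant perverse sheaf supported on a projective Schubert variety $\overline O\subset G(L_x)/K_x$. The Hecke functor $\cF\mapsto\cP\star\cF$ preserves $D^\pm$, and $\mathbb D(\cP\star\cF)=\mathbb D\cP\star\mathbb D\cF$. Let $f\colon\overline O\to\mathcal B$ be the map that modifies $g_1$ at $x$. The stalk of $\cP\star\cF$ at $g_1$ is
\[
R\Gamma_c(\overline O,\cP\otimes f^*\cF)=R\Gamma_c(U,f_!\cP\otimes\cF).
\]
The map $f$ is affine, because the isomorphisms between two torsors over $X-x$ with bounded poles at $x$ form an affine scheme. By Artin's theorem, $f_!\cP$ lies in perverse degrees $\geq0$, hence in ordinary degrees $\geq-c$ on $U$. The stabilizers of $U$ have unipotent identity components, so $R\Gamma_c(U,-)$ lowers degrees by a bounded amount. Thus $\cP\star-$ lowers degrees by at most $c$, \emph{uniformly in $\cP$}. By duality it also raises degrees by at most $c$, uniformly in $\cP$.

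Take for $\cP$ the extension by zero of $\Ql[d]$ from the affine cell $K_x\lambda(t)K_x/K_x$, which is perverse. Take for $\cF$ the part in $D^\pm$ of the direct image with compact support of $\Ql$ from the point $g_2$. It lies in degrees $\leq c$. For the appropriate sign, the stalk above is $R\Gamma_c(Z,\cL)[d]$, and the required vanishing follows.
\end{proof}

\subsection{The untwisted case}
In this subsection we first replace the level at $x$ by a hyperspecial subgroup $K_0$ containing the Iwahori subgroup. Let $I^+\subset K_0$ be the inverse image of the positive maximal unipotent subgroup. Let $\rho^\vee$ be the half-sum of the positive coroots, a cocharacter of the adjoint group, and put $J=\rho^\vee(t)^{-1}I^+\rho^\vee(t)$. The sum of the simple root coordinates and an Artin--Schreier sheaf define a character sheaf $\cL_\psi$ on $J$, with trace function $\psi$. It is trivial on the connected kernel $J'$ of that sum.

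We use the geometric Casselman--Shalika theorem~\cite{FGV} in the following form~\cite[\S3]{BGMRR}. For dominant $\lambda$, the orbit $J\lambda(t)K_0/K_0$ is an affine space of dimension $d_\lambda=\deg(x)\langle2\rho,\lambda+\rho^\vee\rangle$, and $\cL_\psi$ descends to it. The $!$- and $*$-extensions of $\cL_\psi[d_\lambda]$ to the affine Grassmannian coincide. If $\Delta_\lambda$ denotes this extension, then $\Delta_0\star IC_\lambda\simeq\Delta_\lambda$.

Let $w_\lambda$ be the function on $G(F_{n,x})$ supported on $J\lambda(t)K_0$, with $w_\lambda(j\lambda(t)k)=Q^{-\langle\rho,\lambda\rangle}\psi(j)$. We give $K_0^{\varphi^n}$ volume one, and let $w_\lambda$ act on functions with the fixed level away from $x$.

\begin{lemma}\label{l:whittaker}
There is $c$ such that $w_\lambda$ has growth at most $c$ for all dominant $\lambda$.
\end{lemma}

\begin{proof}
Let $\Bun_1$ and $\Bun_2$ be the stacks with level $J'$ and $K_0$ at $x$. Let $p_1,p_2$ be the projections to them from the correspondence of type $J\lambda(t)K_0$. The map $p_1$ is affine, and $p_2$ is smooth of relative dimension at most $d_\lambda+c$. The closure of the orbit compactifies $p_1$, and is locally trivial over $\Bun_2$. Since the two extensions of $\cL_\psi$ agree, we have
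\[
p_{1!}(\cL_\psi\otimes p_2^*\cF)=p_{1*}(\cL_\psi\otimes p_2^*\cF)
\]
for every constructible $\cF$. By Artin's theorem this functor raises perverse degrees by at most $d_\lambda+c$.

Let $g_i$ be a point of $\Bun_i$ whose automorphism group has dimension $a_i$, and let $Z$ be the fiber of the correspondence over $(g_1,g_2)$. Take for $\cF$ the direct image with compact support of $\Ql$ from $g_2$. It lies in degrees $\leq2a_2$ on a substack of dimension $-a_2$, hence in perverse degrees $\leq a_2$. Taking the stalk at $g_1$, we find
\[
H^i_c(Z,\cL_\psi)=0\qquad\text{for $i>d_\lambda+a_1+a_2+c$.}
\]
Up to a factor $q^{cn}$, the matrix entry of $w_\lambda$ in orthonormal bases is
\[
q^{-nd_\lambda/2}\,|\Aut(g_1)(k_n)|^{-1/2}\,|\Aut(g_2)(k_n)|^{-1/2}\sum_{Z(k_n)}\psi .
\]
We have $|\Aut(g_i)(k_n)|\geq(q^n-1)^{a_i}$. For bounded heights, the $a_i$ and the Betti numbers are bounded, so the entry is at most $Cq^{cn}$.
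\end{proof}

\begin{proposition}\label{p:generic}
In the untwisted case there is $c$ such that $\theta_\lambda\dd^{2r_0}$ has growth at most $c$ for all $\lambda\in\Lambda$.
\end{proposition}

\begin{proof}
Let $\mathrm{ch}_\mu$ be the irreducible character of $\widehat G$ of highest weight $\mu$, viewed as a spherical function by the Satake isomorphism. Then $w_0*\mathrm{ch}_\mu=w_\mu$. Indeed the two sides are proportional by the isomorphism of sheaves, and they agree at $\mu(t)$.

Let $\beta$ be the Satake transform of $w_0^**w_0$. The $w_\mu$ have disjoint supports, so the integral of $\beta\,\mathrm{ch}_\mu$ against the Plancherel measure vanishes for $\mu\neq0$. Hence $\beta$ times the Plancherel measure is $\|w_0\|^2$ times the Weyl measure of the compact form of $\widehat G$. Macdonald's formula for the Plancherel measure~\cite{Mac} now gives
\[
\beta=Q^{\langle2\rho,\rho^\vee\rangle}\Bigl(\sum_{w\in W}Q^{-\operatorname{length}(w)}\Bigr)^{-1}\dd .
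\]
So $\mathrm{ch}_\mu\dd$, as a spherical operator, is a bounded multiple of $w_0^**w_\mu$. By Lemma~\ref{l:whittaker}, $z\dd e_j$ has growth at most $c$ for every $z\in\Z[\Lambda]^W$ and every hyperspecial idempotent $e_j$.

Choose finitely many $\theta_{\mu_i}$ that generate $\Z[\Lambda]$ over $\Z[\Lambda]^W$, and write $\theta_\lambda=\sum_i z_i\theta_{\mu_i}$. By Lemma~\ref{l:hecke}(ii),
\[
\theta_\lambda\dd^{2r_0}=\sum_{i,j}\theta_{\mu_i}f_j\,(z_i\dd e_j)\,f_j' .
\]
The outer factors do not depend on $\lambda$, which proves the proposition.
\end{proof}

\section{Temperedness at a split place}\label{s:split}

We combine the last two sections, and then remove the constant $c$ by scaling $\lambda$. Put $r=0$ in the mgs case and $r=r_0$ in the untwisted case. Define elements of $\cH_{q_x}$ by
\[
B_n(\lambda)=\theta_{n\lambda}\prod_\alpha(1-q_x^{-n}\theta_{n\alpha})^{2r}.
\]
Let $\lambda$ be very regular and $l$ a large integer. Every monomial of $\theta_{l\lambda}\dd^{2r}\in\cH_Q$ is then very regular, and we may apply Proposition~\ref{p:trace} to each. The twisted trace is supported in a region of bounded height by Lemma~\ref{l:support}, and $\varphi$ is unitary and preserves the height. Lemma~\ref{l:count} and Propositions~\ref{p:mgs} and~\ref{p:generic} give
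\begin{equation}\label{e:key}
|\Tr(B_n(l\lambda)\mid\cA_1)|=|\Tr(\theta_{l\lambda}\dd^{2r}\varphi\mid\cA_n)|\leq Cq^{cn},
\end{equation}
with $c$ independent of $\lambda$ and $l$.

\begin{lemma}\label{l:power}
Let $\cA$ be a finite-dimensional unitary $\cH_{q_x}$-module on which $\dd^{2r}$ is invertible. Suppose that $\tr(B_n(l\lambda)\mid\cA)$ satisfies the bound \eqref{e:key}. Then $|\lambda(s)|\leq1$ for every exponent $s$ of $\cA$ and every dominant $\lambda$.
\end{lemma}

\begin{proof}
By density we may take $\lambda$ very regular. After replacing it by a multiple, no ratio of two distinct values $\zeta=\lambda(s)$ is a root of unity. The trace is $\sum_\zeta\zeta^{ln}D_\zeta(n)$, where $D_\zeta(n)$ is the sum of $\prod_\alpha(1-q_x^{-n}\alpha(s)^n)^{2r}$ over the exponents with $\lambda(s)=\zeta$, counted with multiplicity. Since $\dd$ is self-adjoint, $D_\zeta(1)>0$.

Write $n=1+mj$. Then $D_\zeta$ is a nonzero linear combination of sequences $\beta^j$, with $\beta$ in a finite subset of $\C^\times$ independent of $l$. For large $l$, distinct pairs $(\zeta,\beta)$ give distinct numbers $\zeta^{lm}\beta$. The bound therefore forces $|\zeta^{lm}\beta|\leq q^{cm}$ for every pair that occurs. Letting $l\to\infty$ gives $|\zeta|\leq1$.
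\end{proof}

\begin{theorem}\label{t:mgs}
Let $\pi$ be cuspidal, mgs at $u$, and unramified at a split place $x\neq u$. Then $\pi_x$ is tempered.
\end{theorem}

\begin{proof}
Choose $K$ so that $\pi$ contributes to $\cA_1$. By Lemma~\ref{l:cusp}, the functions in $\cA_1$ vanish where $\hgt>R_0$, so $\cA_1$ is finite-dimensional. Lemma~\ref{l:power} applies to it, and its conclusion is Casselman's criterion for $\pi_x$.
\end{proof}

In the untwisted case, $\cZ$ acts on $\cA_1$ by commuting bounded normal operators. Let $\Sigma\subset\widehat T/W$ be their joint spectrum. We call $s$ \emph{compact} if $|\lambda(s)|=1$ for all $\lambda\in\Lambda$.

\begin{theorem}\label{t:generic}
Every $s\in\Sigma$ with $\dd(s)\neq0$ is compact. In particular, if $\pi$ is cuspidal and $\pi_x$ is unramified and generic, then $\pi_x$ is tempered.
\end{theorem}

\begin{proof}
Call $s$ \emph{bad} if it is not compact and $\dd(s)\neq0$. This is an open condition. We argue by induction on $\dim G$, for all levels at once. We use the spectral decomposition~\cite[V.3, VI.2]{MW}. The discrete part of $\cA_1$ is finite-dimensional. Its complement comes from direct integrals of representations induced from unitary discrete automorphic representations $\tau$ of proper Levi subgroups $M$.

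Suppose that $\tau_x$ has Iwahori-fixed vectors, with parameter $s$, and that $\dd(s)\neq0$. The derived group of $M$ is simply connected and split at $x$. Forms in $\tau$ restrict to square-integrable forms on it, since they are invariant under an open subgroup. By induction, $s$ is unitary on the coroot lattice of $M$. It is unitary on the central cocharacters of $M$, as $\tau_x$ is unitary. So $s$ is compact.

It follows that $\Sigma$ has finitely many bad points, that they are isolated, and that the corresponding spectral projection $P$ has a finite-dimensional image $\cA$. We will check that $\cA$ satisfies the hypothesis of Lemma~\ref{l:power}. Write $B_n=B_n(l\lambda)$.

First, $\|B_n(1-P)\|\leq Cq^n$. Indeed $B_n$ vanishes on the spectral subspace where $\dd=0$. On the spectral subspace where $s$ is compact, the central factor of $B_n$ is bounded. There $\theta_{l\lambda}$ has spectral radius at most one, because it is a root of $\prod_{w\in W}(Y-\theta_{lw\lambda})\in\cZ[Y]$.

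Second, elements of $\cA$ decay exponentially in the height. By Stone--Weierstrass and interpolation, there is $z\in\cZ$ equal to $1$ at the bad points, with $|z|\leq\frac12$ on the rest of $\Sigma$. Every element of $\cA$ is $Pf$ for a finitely supported $f$, and $\|Pf-z^jf\|\leq2^{-j}\|f\|$. The support of $z^jf$ has height $O(j)$. Hence $\|(1-1_R)P\|=O(e^{-\varepsilon R})$ for some $\varepsilon>0$.

Take $R=n^2$. For large $n$, Lemma~\ref{l:support} gives
\[
\Tr(B_n\mid\cA_1)=\tr(1_RB_n)=\tr(B_n\mid\cA)-\tr\bigl((1-1_R)PB_n\bigr)+\tr\bigl(1_RB_n(1-P)\bigr).
\]
The second term on the right tends to zero, since $\|B_n\|\leq C^n$. The third is at most $Cq^{2n}$, since the rank of $1_R$ is polynomial in $n$ by Lemma~\ref{l:count}. So \eqref{e:key} holds for $\cA$.

By Lemma~\ref{l:power}, the exponents of $\cA$ satisfy $|\lambda(s)|\leq1$ for all dominant $\lambda$. They form a $W$-stable set by Lemma~\ref{l:hecke}(i), so they are compact. Hence $\cA=0$.
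\end{proof}

\section{Purity of Lafforgue--Langlands parameters}\label{s:parameters}

We now show that each hypothesis of Theorem~\ref{t:main} makes the global parameter pure. Let $\pi$ be cuspidal. V.~Lafforgue's excursion operators~\cite{VL} commute with $G(\A_F)$, so we may realize $\pi$ in a space of cusp forms on which they act by a character. Let $\sigma$ be the corresponding semisimple parameter, with values in ${}^LG(\Ql)$. At every place $v$, the semisimplification of $\sigma|_{W_{F_v}}$ is the local parameter $\sigma_{\pi_v}$ of Genestier--Lafforgue~\cite{GL}, which equals that of Fargues--Scholze~\cite[Thms.~A and C]{LH1}. Local parameters are compatible with parabolic induction and with the Satake isomorphism.

By~\cite[Thm.~VII.6]{LL}, the representation $\hg$ of the Galois group is a direct sum of pure representations, for our fixed isomorphism $\Ql\simeq\C$. The weights grade the Lie algebra $\hg$. They are thus the eigenvalues of $\operatorname{ad}h_\sigma$ for an element $h_\sigma\in\hg$ fixed by $\sigma$. We say that $\sigma$ is \emph{pure} if $h_\sigma=0$.

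At a place $v$, choose a geometric Frobenius element. Let $h_v\in\hg$ act by $i$ on its generalized eigenspaces with eigenvalues of absolute value $q_v^{i/2}$. Let $\sn\in\hg$ be the monodromy operator, so that $[h_v,\sn]=-2\sn$ and $[h_\sigma,\sn]=0$. Deligne's theorem~\cite[1.8.4]{Del} says that there is a possibly zero $\mathfrak{sl}_2$-triple
\begin{equation}\label{e:triple}
(\sn^+,\ h_v-h_\sigma,\ \sn).
\end{equation}
By uniqueness, $\sn^+$ commutes with $h_\sigma$.

\begin{proposition}\label{p:pure}
Under any of the hypotheses {\rm(a)--(d)}, the parameter $\sigma$ is pure.
\end{proposition}

\begin{proof}
By Theorems~\ref{t:mgs} and~\ref{t:generic}, each of (a) and (b) implies (d) at some place. Under (d) we have $h_u=0$. Then $\sn=0$, and \eqref{e:triple} gives $h_\sigma=0$.

Under (c), compatibility with induction lets us take $h_u=2\rho$. Then $\sn$ is a sum of nonzero root vectors for the negatives of the simple roots in some set $\Theta$, and $\sn^+$ lies in the sum of the simple root spaces. By \eqref{e:triple}, $h_u-h_\sigma$ lies in the span of the coroots of $\Theta$, and every root in $\Theta$ takes the value $2$ on it. So $h_\sigma=2\rho-2\rho_\Theta$, which is dominant. Suppose that $h_\sigma\neq0$, and choose a nonzero dominant $\lambda\in\Lambda$ orthogonal to $\Theta$.

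Let $x$ be a split place at which $\pi$ and $\sigma$ are unramified. The Satake parameter of $\pi_x$ has hyperbolic part $q_x^{h_\sigma/2}$. By the Langlands classification, $\pi_x$ has an exponent $s$ whose hyperbolic part is dominant, so that $|\lambda(s)|=q_x^{\langle\rho,\lambda\rangle}$. The compression of $\pi_x(\lambda(t)^j)$ to $\pi_x^I$ is $q_x^{-j\langle\rho,\lambda\rangle}\theta_\lambda^j$, and therefore does not tend to zero. By the Howe--Moore theorem~\cite{HM}, some simple factor of $G(F_x)$ acts trivially on $\pi_x$. By strong approximation, the adelic points of an $F$-simple factor of $G$ act trivially on $\pi$. This factor is isotropic at $u$, so it acts nontrivially on the Steinberg representation, a contradiction.
\end{proof}

This already proves Theorem~\ref{t:main} at the unramified places, where $h_v=h_\sigma$.

\section{Ramified places}\label{s:ramified}

Fix a place $v$ and put $E=F_v$. In \S\ref{sub:filtration} we prove a local identity on Jacquet modules. In \S\ref{sub:shtukas} we transfer it to the parameter $\sigma$, and in \S\ref{sub:monodromy} we compare it with the monodromy.

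\subsection{A filtration on Jacquet modules}\label{sub:filtration}
Let $\cO=\overline{\Z}_\ell$. In this section $\Bun_G$ is the stack of $G$-bundles on the Fargues--Fontaine curve of $E$, and $i$ is the inclusion of the locus $[*/G(E)]$ of trivial bundles. A representation $\sV$ of ${}^LG$ on a finite free $\cO$-module gives a Hecke operator
\[
T_\sV\cF=p_{1!}(p_2^*\cF\otimes\mathcal S_\sV)
\]
on \'etale complexes with coefficients in $\cO/\ell^r$, with an action of $W_E$~\cite[IX.2]{FS}. Here the Hecke stack classifies modifications between bundles $\cE_1$ and $\cE_2$, and $\mathcal S_\sV$ is the Satake sheaf of $\sV$ on the affine Grassmannian of $\cE_1$.

The excursion operators give elements of the Bernstein center over $\cO$. They define the parameters $\sigma_\tau$, compatibly with twisting, central characters and parabolic induction~\cite[IX.5--IX.7]{FS}. With our normalization of $T_\sV$, Lubin--Tate theory shows that for $\G_m$ geometric Frobenius elements correspond to uniformizers. The other usual normalization differs by the Chevalley involution, which does not change the isomorphism class of $\operatorname{Ad}\circ\sigma_\tau$.

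Let $P=MN$ be a parabolic subgroup of $G_E$, and $r_P$ the normalized Jacquet functor. The sum $\eta$ of the roots of $N$ is a central cocharacter of ${}^LM$. It defines a grading $\sV=\bigoplus_j\sV_j$. Put $\sV_+=\bigoplus_{j>0}\sV_j$ and $\sV_-=\bigoplus_{j\leq0}\sV_j$. Fix a geometric Frobenius element $\gamma\in W_E$.

\begin{proposition}\label{p:local}
There are polynomials $f_+$ and $f_-$, with coefficients in the Bernstein center of $M(E)$ over $\cO$, with the following properties.
\begin{enumerate}[\rm(i)]
\item On an irreducible $\Ql$-representation $\tau$ of $M(E)$, $f_\pm$ specializes to a nonzero multiple $f_\pm^\tau$ of the characteristic polynomial of $\sigma_\tau(\gamma)$ on $\sV_\pm$.
\item For every $r$, every $\cF\in D(\Bun_G,\cO/\ell^r)$ and every $\delta\in W_E$, the operator $f_+(\gamma)\,\delta\,f_-(\gamma)$ vanishes on $r_PH^0(i^*T_\sV\cF)$.
\end{enumerate}
\end{proposition}

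\begin{proof}
Let $\mathsf p$ and $\mathsf q$ be the maps from $\Bun_P$ to $\Bun_G$ and $\Bun_M$, and let $\delta_P$ be the modulus character. Put $\CT=\delta_P^{1/2}\otimes\mathsf q_!\mathsf p^*$. Up to a shift on each component, this is the constant term functor of~\cite{HHS}. Over the trivial $M$-bundle, $\mathsf q$ is the map $[*/P(E)]\to[*/M(E)]$, and $\mathsf q_!$ is the functor of $N(E)$-coinvariants twisted by $\delta_P^{-1}$. So $i^*\CT=r_Pi^*$.

By base change, $\mathsf q_!\mathsf p^*T_\sV\cF$ is a direct image with compact support from the stack of modifications together with a $P$-reduction of $\cE_1$. Stratify this stack by the $\eta$-degree $j$ of the semi-infinite orbit that contains $\cE_2$, in the affine Grassmannian of $\cE_1$. Finitely many strata meet the support of $\mathcal S_\sV$, and each locus $j\geq j_0$ is open. The $j$th stratum is the degree $j$ part $\Hk_P^j$ of the Hecke stack of $P$~\cite[VI.3]{FS}.

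Consider the map $\Hk_P^j\to\Hk_M^j\times_{\Bun_M}\Bun_P$ that remembers the modification of $M$-bundles and the $P$-bundle $\cE_2$. Its fibers are semi-infinite orbits of degree $-j$ in the affine Grassmannian of $\cE_2$. Geometric Satake is compatible with restriction to $M$~\cite[VI.7, VI.11]{FS}. So the direct image with compact support of $\mathcal S_\sV$ along this map is the pullback of $\mathcal S_{\sV_j}[j](j/2)$. By the projection formula and base change, the stratum contributes $T_{\sV_j}(\mathsf q_!\mathsf p^*\cF)[j](j/2)$. Twisting a sheaf by $\delta_P^{1/2}$ twists the action of $W_E$ on its image under $T_{\sV_j}$ by $(j/2)$. We conclude that $\CT(T_\sV\cF)$ has a finite $W_E$-equivariant filtration with graded pieces
\[
T_{\sV_j}(\CT\cF)[j],
\]
in which the pieces with larger $j$ are subobjects.

Let $d$ be the rank of $\sV_j$. The antisymmetrizer vanishes on $\sV_j^{\otimes(d+1)}$. Insert $\gamma$ on $d$ of the legs, and close these legs by creation and annihilation. As in~\cite[\S7]{VL} and~\cite{Kos}, this gives the Cayley--Hamilton relation $f_j(\gamma)=0$ on the functor $T_{\sV_j}$. Here $f_j$ is the polynomial, with excursion operators as coefficients, that represents $d!$ times the characteristic polynomial of $\gamma$ on $\sV_j$. Put $f_+=\prod_{j>0}f_j$ and $f_-=\prod_{j\leq0}f_j$. Then (i) holds. The part $j>0$ of the filtration defines a $W_E$-stable submodule of $r_PH^0(i^*T_\sV\cF)$. It is killed by $f_+(\gamma)$, and the quotient is killed by $f_-(\gamma)$. This gives (ii).
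\end{proof}

\begin{remark}
The constant sheaf gives a check on the signs. Let $G$ be split, $P$ a Borel subgroup, and $\sV$ irreducible of highest weight $\lambda$. The smallest step of the filtration is then the top cohomology of the Schubert variety. On it $\gamma$ acts by $q_v^{\langle\rho,\lambda\rangle}$. This is the value at $\lambda(t)$ of the exponent $\delta_P^{-1/2}$ of the trivial representation.
\end{remark}

\subsection{Cohomology of shtukas}\label{sub:shtukas}
Let $\sV$ now be a representation of the global $L$-group. Fix a sufficiently small level away from $v$ at which $\pi$ has nonzero invariants. Let $A$ be the module of compactly supported smooth $\cO$-valued functions on $G(F)\backslash G(\A_F)$ with this level. Let $\mathcal M$ be the degree zero compactly supported cohomology, over $\cO$, of the stack of shtukas with two legs and coefficients $\sV\boxtimes\sV^\vee$, with the same level away from $v$ and infinite level at $v$. We use two results.

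\begin{itemize}
\item (Xue~\cite{Xue}.) The smooth $G(E)$-module $\mathcal M$ carries a commuting action of $W_F\times W_F$. The creation and annihilation maps $A\to\mathcal M\to A$ are $G(E)$-equivariant. Inserting $(w,1)$ between them gives the excursion operator $S_w$. It preserves cusp forms, and acts on $\pi$ by $\tr(\sigma(w)\mid\sV)$.
\item (Li-Huerta~\cite[Thm.~E]{LH2}.) There is a complex $\cF_0$ on $\Bun_G$, with coefficients in $\cO$, and an isomorphism $\mathcal M\simeq H^0(i^*T_\sV T_{\sV^\vee}\cF_0)$ equivariant for $G(E)\times W_E\times W_E$.
\end{itemize}

The second result is stated in~\cite{LH2} for a finite set of places. We put both legs at $v$, and at the other places we restrict to the trivial bundle and take invariants under a pro-$p$ open subgroup. We need it only on cohomology groups, where the Weil group action is that of~\cite{Xue}; see the first remark after the theorem. The complex $\cF_0$ is motivic, and its reductions modulo $\ell^r$ are \'etale complexes.

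\begin{proposition}\label{p:global}
Let $\tau$ be an irreducible quotient of $r_P(\pi_v)$. For every $\delta\in W_E$, we have
\[
f_+^\tau(\sigma(\gamma))\,\sigma(\delta)\,f_-^\tau(\sigma(\gamma))=0\qquad\text{on $\sV\otimes\Ql$.}
\]
\end{proposition}

\begin{proof}
Let $B=f_+(\gamma)\delta f_-(\gamma)$ act on $r_P\mathcal M$ through the first leg. The module $\mathcal M/\ell^r$ embeds in $H^0(i^*T_\sV\cF)$, where $\cF$ is the reduction of $T_{\sV^\vee}\cF_0$ modulo $\ell^r$. Since $r_P$ is exact, Proposition~\ref{p:local} shows that $B$ vanishes modulo $\ell^r$ for every $r$.

For $w\in W_F$, compose creation, $B$, $(w,1)$ and annihilation. We get an endomorphism of $r_PA$ that vanishes modulo every $\ell^r$. It is a linear combination of the operators $S_{w\gamma^a\delta\gamma^b}$ with coefficients in the Bernstein center of $M(E)$. So it preserves $r_PA_0$, where $A_0\subset A$ is the submodule of cusp forms. As $A/A_0$ is torsion-free, its restriction to $r_PA_0$ also vanishes modulo every $\ell^r$.

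The module $A_0$ comes from an admissible $\Z_\ell[G(E)]$-module. Jacquet functors preserve admissibility over $\Z_\ell$~\cite{DHKM}, so $r_PA_0$ is $\ell$-adically separated, and the restriction is zero. Evaluating on $\tau$, we find $\tr(\sigma(w)B_\sigma\mid\sV)=0$ for all $w\in W_F$, where $B_\sigma$ is the operator in the statement. This operator lies in the algebra spanned by $\sigma(W_F)$, which is semisimple. Hence $B_\sigma=0$.
\end{proof}

\subsection{Monodromy and exponents}\label{sub:monodromy}

\begin{theorem}\label{t:ramified}
If $\sigma$ is pure, then $\pi_v$ is tempered at every place $v$.
\end{theorem}

\begin{proof}
Suppose that $\pi_v$ is not tempered. By Casselman's criterion~\cite[III.2]{Wal}, there are a maximal parabolic subgroup $P=MN$ and an irreducible quotient $\tau$ of $r_P(\pi_v)$ whose central character satisfies $|\omega_\tau(\lambda(t))|>1$. Here $\lambda$ is a central cocharacter of $M$ with positive weights on $N$.

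Let $h\in\operatorname{Lie}\widehat M$ define the grading $\hg=\bigoplus_i\hg_i$ by the weights of $\sigma_\tau(\gamma)$. Since $\pi_v$ embeds in the representation induced from $\tau$, the elements $\sigma_\tau(\gamma)$ and $\sigma(\gamma)$ have the same eigenvalues on $\hg$. By \eqref{e:triple}, the weights $i$ are integers.

The cocharacter $\lambda$ gives a character $\widehat\lambda$ of ${}^LM$. Compatibility with central characters shows that $d\widehat\lambda(h)>0$. Let $\kappa$ be the Killing form of $\hg$. The linear form $\kappa(\,\cdot\,,\eta)$ on $\operatorname{Lie}\widehat M$ is invariant under ${}^LM$. As $P$ is maximal, it is a multiple of $d\widehat\lambda$. Both forms are positive on $\eta$, so
\begin{equation}\label{e:positive}
\kappa(h,\eta)>0.
\end{equation}

Put $\hg_{\geq i}=\bigoplus_{j\geq i}\hg_j$ and $d_i=\dim\hg_{\geq i}$, and take
\[
\sV=\bigotimes_{i\geq1}{\bigwedge}^{d_i}\hg .
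\]
The largest weight $w$ of $h$ on $\sV$ occurs only on the line $\bigotimes_{i\geq1}\det\hg_{\geq i}$. The Killing form makes $\hg_j$ dual to $\hg_{-j}$, so the $\eta$-degree of this line is
\[
\sum_{j\geq1}j\tr(\operatorname{ad}\eta\mid\hg_j)=\tfrac12\kappa(h,\eta).
\]
Likewise the smallest weight $-w$ occurs only on a line of $\eta$-degree $-\frac12\kappa(h,\eta)$. By \eqref{e:positive}, $f_-^\tau$ has no root of weight $w$, and $f_+^\tau$ has no root of weight $-w$.

Now let $\sigma(\gamma)$ act on $\sV$. It has the same weights, so its parts of weights $w$ and $-w$ are eigenlines $\ell_+$ and $\ell_-$. The operator $f_-^\tau(\sigma(\gamma))$ is nonzero on $\ell_+$, and $f_+^\tau(\sigma(\gamma))$ is nonzero on $\ell_-$. Since $h_\sigma=0$, \eqref{e:triple} gives $\sn^w\ell_+=\ell_-$. Therefore
\[
f_+^\tau(\sigma(\gamma))\,\sn^w\,f_-^\tau(\sigma(\gamma))\neq0.
\]
But $\sn$ is a multiple of the logarithm of a unipotent element in the image of inertia. So $\sn^w$ is a linear combination of operators $\sigma(\delta)$ with $\delta\in W_E$. This contradicts Proposition~\ref{p:global}.
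\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:sc} we may take $G$ semisimple and simply connected. The parameter $\sigma$ is pure by Proposition~\ref{p:pure}. By Theorem~\ref{t:ramified}, every $\pi_v$ is tempered.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGMRR} R.~Bezrukavnikov, D.~Gaitsgory, I.~Mirkovi\'c, S.~Riche and L.~Rider, \emph{An Iwahori--Whittaker model for the Satake category}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem{BG} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. \textbf{150} (2002).

\bibitem{CH} D.~Ciubotaru and M.~Harris, \emph{On the generalized Ramanujan and Arthur conjectures over function fields}, arXiv:2311.15300.

\bibitem{Clo} L.~Clozel, \emph{Spectral theory of automorphic forms}, IAS/Park City Math. Ser. \textbf{12}, 2007.

\bibitem{CF} S.~Cotner and T.~Feng, \emph{Local Langlands functoriality for Yu's supercuspidals I, II}, arXiv:2609.16381 and arXiv:2609.16387.

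\bibitem{DHKM} J.-F.~Dat, D.~Helm, R.~Kurinczuk and G.~Moss, \emph{Finiteness for Hecke algebras of $p$-adic groups}, J. Amer. Math. Soc. \textbf{37} (2024).

\bibitem{Del} P.~Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem{FR} J.~F{\ae}rgeman and S.~Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem{FS} L.~Fargues and P.~Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{Fli} Y.~Flicker, \emph{Regular trace formula and base change for $\mathrm{GL}(n)$}, Ann. Inst. Fourier \textbf{40} (1990).

\bibitem{FGV} E.~Frenkel, D.~Gaitsgory and K.~Vilonen, \emph{Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. \textbf{153} (2001).

\bibitem{GLR} D.~Gaitsgory, V.~Lafforgue and S.~Raskin, \emph{Tempered vs generic automorphic functions and the canonical filtration on automorphic functions}, arXiv:2603.26925.

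\bibitem{GL} A.~Genestier and V.~Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

\bibitem{HHS} L.~Hamann, D.~Hansen and P.~Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, arXiv:2409.07363.

\bibitem{Har1} G.~Harder, \emph{Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern}, Invent. Math. \textbf{7} (1969).

\bibitem{Har2} G.~Harder, \emph{\"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III}, J. reine angew. Math. \textbf{274/275} (1975).

\bibitem{Hei} J.~Heinloth, \emph{Uniformization of $\mathcal G$-bundles}, Math. Ann. \textbf{347} (2010).

\bibitem{HM} R.~Howe and C.~Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979).

\bibitem{Kato} S.~Kato, \emph{Irreducibility of principal series representations for Hecke algebras of affine type}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1982).

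\bibitem{Kos} T.~Koshikawa, \emph{Eichler--Shimura relations for local Shimura varieties}, preprint, 2021.

\bibitem{Kot} R.~Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compositio Math. \textbf{60} (1986).

\bibitem{Lab} J.-P.~Labesse, \emph{Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable}, Duke Math. J. \textbf{61} (1990).

\bibitem{LL} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem{VL} V.~Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{Li} J.-S.~Li, \emph{Some results on the unramified principal series of $p$-adic groups}, Math. Ann. \textbf{292} (1992).

\bibitem{LH1} S.~D.~Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem{LH2} S.~D.~Li-Huerta, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $z$-adique globale}, arXiv:2602.04978.

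\bibitem{Lom1} L.~Lomel\'i, \emph{Functoriality for the classical groups over function fields}, Int. Math. Res. Not. (2009).

\bibitem{Lom2} L.~Lomel\'i, \emph{Ramanujan conjecture and Riemann hypothesis for the unitary groups over function fields}, arXiv:2610.23985.

\bibitem{Lus} G.~Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque \textbf{101--102} (1983).

\bibitem{Mac} I.~G.~Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Publ. Ramanujan Inst. \textbf{2}, 1971.

\bibitem{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem{OA1} OpenAI, \emph{Ramanujan--Arthur decompositions of cuspidal functions at full finite level}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem{OA2} OpenAI, \emph{Temperedness at ramified places for globally generic exceptional groups}, preprint, October 2026, \url{https://github.com/openai/math}.

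\bibitem{ST} W.~Sawin and N.~Templier, \emph{On the Ramanujan conjecture for automorphic forms over function fields I. Geometry}, J. Amer. Math. Soc. \textbf{34} (2021); arXiv:1805.12231.

\bibitem{Sil} A.~Silberger, \emph{Isogeny restrictions of irreducible admissible representations are finite direct sums of irreducible admissible representations}, Proc. Amer. Math. Soc. \textbf{73} (1979).

\bibitem{Wal} J.-L.~Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003).

\bibitem{Xue} C.~Xue, \emph{Smoothness of cohomology sheaves of stacks of shtukas}, arXiv:2012.12833.

\end{thebibliography}

\end{document}
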